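\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\textbf{Average-radius list-recoverability\\ of randomly punctured codes}\\ \vspace{.3cm}\Large Distance is enough}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
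\maketitle

\begin{abstract}
We study the codes obtained by keeping $n$ random coordinates of a long code. Random linear codes, random Reed--Solomon codes and random algebraic-geometry codes all arise in this way. Over large fields each of these families achieves list-decoding capacity, by arguments that depend on its algebraic structure. For a long code known only to have distance close to $1$, the available bounds miss capacity by a constant factor in the rate or worse.

We show that, for linear codes, distance is the only structure needed.
\begin{itemize}
\item \textbf{Optimal list-decoding from every linear code of large distance.} Take any linear code of relative distance $1-2^{-\poly(L/\eps)}$, over any finite field. With high probability, a random puncturing of rate $R$ comes within $\eps$ of the generalized Singleton bound for lists of size $L$, even in the average-radius sense. In particular it can be list-decoded to radius $1-R-\eps$ with list size $O(1/\eps)$.
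\item \textbf{Average-radius list-recovery.} The same puncturings are list-recoverable from average agreement $\alpha>R$ and input lists of size $\ell$, with output lists of size $(\ell/\alpha)^{O(\alpha/(\alpha-R))}$. This matches the bound of Brakensiek, Chen, Dhar and Zhang for random linear codes.
\item \textbf{The role of linearity.} Over a fixed alphabet, random puncturings of any code of near-optimal distance achieve capacity, whether or not the code is linear. Over large alphabets, constant list size can fail for nonlinear codes.
\end{itemize}
The proof is short, and uses neither the GM-MDS theorem nor any algebraic geometry.
\end{abstract}

\section{Introduction}

A random linear code can be described as follows: start from the Hadamard code, which has one coordinate for every linear functional, and keep $n$ coordinates at random. The same operation applied to a full-length Reed--Solomon code gives a Reed--Solomon code with random evaluation points. It is called \emph{random puncturing}, and it is the source of many of the best list-decodable codes we know.

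Rudra and Wootters~\cite{RW18} asked how closely a random subspace resembles a random set, and looked for one argument that would explain list-decoding and list-recovery in all parameter regimes. For subspaces much of this is now understood. Their earlier work~\cite{RW14} suggests that the explanation should have little to do with the Hadamard code. They showed that \emph{every} code of near-optimal distance has puncturings whose rate is optimal up to logarithmic factors. This leads to the following question.

\begin{question}\label{q:main}
Suppose that all we know about a code is that its distance is close to the best possible. Is a random puncturing of it as list-decodable, and as list-recoverable, as a random linear code of the same rate?
\end{question}

Distance is a statement about pairs of codewords, while list-decoding is about many codewords at once. The Johnson bound is the most that one implies about the other for a fixed code. Question~\ref{q:main} asks whether random puncturing closes the whole of the remaining gap. We show that for linear codes it does.

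\subsection{Basic definitions and context}

We follow the conventions of~\cite{RW18}. Distances are relative Hamming distances.

\begin{definition}
A code $C\subseteq\Sigma^n$ is \emph{$(\rho,L)$-average-radius list-decodable} if for every $z\in\Sigma^n$ and every set $\Lambda$ of at least $L$ codewords, $\frac1{|\Lambda|}\sum_{c\in\Lambda}\dist(c,z)\ge\rho$. It is \emph{$(\alpha,\ell,L)$-average-radius list-recoverable} if for all $S_1,\dots,S_n\subseteq\Sigma$ of size at most $\ell$ and every set $\Lambda$ of at least $L$ codewords,
\[ \frac1{|\Lambda|n}\sum_{c\in\Lambda}\,|\{i: c_i\in S_i\}|\le\alpha. \]
\end{definition}

These notions imply ordinary list-decodability and list-recoverability. It is enough to check them on sets of size exactly $L$, by averaging over subsets. Over an alphabet of size $q$, list-decoding capacity at radius $\rho$ is $1-H_q(\rho)$, which tends to $1-\rho$ as $q$ grows. For a fixed $L$, the \emph{generalized Singleton bound} of Shangguan and Tamo~\cite{ST20} limits the radius of a code of rate $R$ to $(1-1/L)(1-R)+o(1)$.

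\begin{definition}
A \emph{random $n$-puncturing} of $\cD\subseteq\Sigma^N$ is the code $\{(c_{j_1},\dots,c_{j_n}):c\in\cD\}$, where $j_1,\dots,j_n\in[N]$ are independent and uniform. Its \emph{rate} is $R=\log_{|\Sigma|}|\cD|/n$.
\end{definition}

If two words of $\cD$ have the same puncturing we count them separately, which only strengthens our upper bounds on list size.

\paragraph{Two kinds of results.}
One line of work assumes little about $\cD$ beyond its distance. Chaining arguments~\cite{Woo13,RW14} lose constant or logarithmic factors in the rate. Counting arguments~\cite{LP20,FKS22,GST23} also stop short of capacity. Guruswami and Mosheiff~\cite{GM22} do match random linear codes, but they need the distance to be within $q^{-\Omega(L)}$ of $1-1/q$. This is suited to small fields, and it excludes Reed--Solomon codes and most other codes over large ones.

A second line of work reaches the generalized Singleton bound over large fields, for particular families. These are Reed--Solomon and random linear codes~\cite{BGM23,GZ23,AGL24,LMS25}, polynomial codes~\cite{BDG24}, and algebraic-geometry codes~\cite{BDGZ24}. The proofs need certain determinants, of high degree in each sampled coordinate, to be nonzero most of the time. They get this from the algebraic structure of the family, usually through the GM-MDS theorem and the irreducibility of an underlying variety. Distance gives no control over such determinants, because it constrains only polynomials of degree one.

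\paragraph{This work: distance is enough.}
We obtain the conclusions of the second line of work from the hypothesis of the first. To our knowledge this was not known even for MDS codes, or even with a list size polynomial in $n$. In fact we need less than random puncturing.

\begin{definition}\label{def:unpred}
A random matrix $G\in\F^{n\times k}$ with rows $g_1,\dots,g_n$ is \emph{$\eta$-unpredictable} if, for every $i$ and every nonzero $v\in\F^k$, we have $\PP[\ip{g_i}{v}=0]\le\eta$ conditioned on any values of the other rows. It generates the code $\{Gv:v\in\F^k\}$, of rate $R=k/n$.
\end{definition}

A random puncturing of a linear code of distance at least $1-\eta$ has an $\eta$-unpredictable generator matrix. Our main theorem applies to every such matrix, once $\eta$ is below a constant that depends on the list size and the gap to capacity. That constant does not depend on the field or on $n$.

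\paragraph{Outline.}
Section~\ref{sec:overview} explains the idea, and Section~\ref{sec:results} states the results and compares them with earlier work. Section~\ref{sec:prelim} sets up the linear algebra. Section~\ref{sec:small} treats small alphabets, where a much easier argument works, and shows why linearity is needed for large ones. Section~\ref{sec:main} states and proves the main theorem.

\paragraph{Notation.}
Throughout, $\F$ is a finite field, $H(X)$ is Shannon entropy, and $H_q$ is the $q$-ary entropy function. We write $x_+=\max\{x,0\}$. A hyperplane always contains the origin. The letter $A$ denotes one sufficiently large absolute constant. We call $(n,\eta)$ \emph{admissible for $(t,\eps)$} if
\begin{equation}\label{eq:adm}
n\ge \frac{At^3}{\eps^5}\qquad\text{and}\qquad \eta\le\Big(\frac{\eps}{2t}\Big)^{At^2/\eps^3}.
\end{equation}
This implies admissibility for $(t',\eps)$ whenever $1\le t'\le t$.

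\section{Overview of approach}\label{sec:overview}

Suppose that $t$ codewords agree with one another too often, and stack their messages as the rows of a $t\times k$ matrix $M$. The agreements at coordinate $i$ are linear equations $\pi_iMg_i=0$, where the matrix $\pi_i$ records who agrees with whom. There are only $2^{O_t(n)}$ such patterns. So it suffices to fix one, in which the equations outnumber the unknowns in a robust sense, and to show that a nonzero solution is extremely unlikely.

Impose the equations one coordinate at a time, and let $K$ be the current space of solutions. The next coordinate $(\pi,g)$ lowers $\dim K$ by $\dim(\pi Kg)$. What does distance say about this number? A matrix is determined by its action on a basis. So if $\dim(\pi Kg)\le r$ for a set of $g$ that spans $\F^k$, then $\dim(\pi K)\le rk$. In other words,
\begin{equation}\label{eq:naive}
\dim(\pi Kg)\ge\dim(\pi K)/k\qquad\text{for all $g$ outside one hyperplane.}
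\end{equation}
Distance tells us that $g$ rarely falls in a given hyperplane. The bound \eqref{eq:naive} is tight at the start, when $K$ is everything. It weakens as $K$ shrinks, and on its own it loses a factor of about $\log t$ in the rate.

The main idea is to apply \eqref{eq:naive} to a larger space. Order the coordinates at random and stop shortly before the end. Let $K^+$ be spanned by the matrices that satisfy all the equations so far, \emph{except at one coordinate}. This space has two properties.

First, $K^+$ is large. Matrices that fail at different coordinates are linearly independent modulo $K$. If the next coordinate typically removes $a$ dimensions, then by symmetry each earlier coordinate contributes at least $a$ dimensions to $K^+$. So $\dim K^+$ is at least about $an$.

Second, a fresh row $g$ can hardly tell $K^+$ from $K$. The number $\dim(Kg)$ lies between $0$ and $t$ and only decreases, so it drops at most $t$ times in the whole process. By symmetry, at a typical time only a constant number of earlier coordinates are \emph{pivotal} for $g$, in the sense that forgetting one of them would enlarge $Kg$. These few coordinates can be set aside at the price of a constant number of extra hyperplanes.

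Together, the two properties give $a\gtrsim\EE\dim(\pi K^+)/k$. Because the equations outnumber the unknowns, the right side exceeds $a$ by a constant factor, which is absurd. So a matrix $G$ that admits a solution must have many rows lying in hyperplanes that were determined before those rows were seen. For an unpredictable matrix this has probability $\eta^{\Omega(n)}$.

Several ingredients come from earlier work. Encoding agreement patterns as linear systems goes back to~\cite{ST20}, and charging a failure to many unlucky rows is the strategy of~\cite{GZ23,AGL24}. The language of profiles, and the extremal subspace in Section~\ref{sec:cons}, are from~\cite{LMS25}. The passage from subspace designs to list sizes is from~\cite{CZ25,BCDZ25}. Counting pivotal coordinates is the standard tool behind sharp thresholds, and was used for erasure decoding in~\cite{KKMPSU17}. What is new is the use of $K^+$ to bound ranks from distance alone.

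\section{Results and related work}\label{sec:results}

The main theorem, Theorem~\ref{thm:main}, is a statement about linear systems. Here we give its consequences for codes. Corollaries~\ref{cor:ld}, \ref{cor:lr} and~\ref{cor:allq} are proved in Section~\ref{sec:cons}.

\subsection{List-decoding over large fields}

\begin{corollary}[List-decoding]\label{cor:ld}
Let $L\ge2$ and $\eps\in(0,1)$, and let $(n,\eta)$ be admissible for $(L,\eps)$. Let $C$ be a random $n$-puncturing, of rate $R<1-\eps$, of any linear code of distance at least $1-\eta$. More generally, let $C$ have rate $R<1-\eps$ and an $\eta$-unpredictable generator matrix. With probability at least $1-2^{-n}$, the code $C$ is
\[ \Big(\big(1-\tfrac1L\big)(1-R-\eps),\ L\Big)\text{-average-radius list-decodable.} \]
\end{corollary}

Taking $L=\lceil1/\eps\rceil$ gives radius $1-R-2\eps$ from distance $1-2^{-\poly(1/\eps)}$. Some exponential dependence is necessary. The Hadamard code has $\eta=1/q$, and at a fixed radius the capacity $1-H_q(\rho)$ is within $\eps$ of $1-\rho$ only if $q\ge2^{\Omega(1/\eps)}$. Table~\ref{tab:ld} gives the comparison with earlier work.

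\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|}
\hline
Source & Long code & Rate & List size\\ \hline\hline
\cite{RW14} & distance $1-1/q-O(\alpha^2)$ & $\Omega\big(\alpha/(\log q\,\log^5\frac1\alpha)\big)$ & $O(1/\alpha)$\\ \hline
\cite{FKS22,GST23} & linear, distance $1-q^{-\Omega(1)}$ & up to $\alpha/(2-\alpha)$ & constant\\ \hline
\cite{GM22} & linear, distance $1-1/q-q^{-\Omega(L)}$ & near that of a random linear code & $L$\\ \hline
\cite{BGM23,GZ23,AGL24} & Reed--Solomon or Hadamard & $\alpha-\eps$ & $O(1/\eps)$\\ \hline
\cite{BDG24,BDGZ24} & polynomial or algebraic-geometry & $\alpha-\eps$ & $O(1/\eps)$\\ \hline
This work & linear, distance $1-2^{-\poly(1/\eps)}$ & $\alpha-\eps$ & $O(1/\eps)$\\ \hline
\end{tabular}
\caption{List-decoding random puncturings to radius $1-\alpha$ over a large field $\F_q$. No rate above $\alpha$ is possible.}
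\label{tab:ld}
\end{table}

The corollary covers the following ensembles.
\begin{itemize}
\item \emph{Every MDS code.} Keep a uniformly random set of $n$ coordinates of any $[N,k]$ MDS code with $N\ge2n/\eta$. Given the other rows, a row is uniform on more than $N/2$ points, fewer than $k$ of which lie in any hyperplane. This includes Reed--Solomon codes over fields of linear size.
\item \emph{Matrices with little entropy.} The entries of $G$ may be any independent random variables that take each value with probability at most $\eta$. For example, they may be bounded integers in a huge prime field, or a fixed matrix plus bounded noise.
\item \emph{Sparse combinations of any good code.} Take any linear code of distance $\delta_0$, and let each new symbol be a random linear combination of $d$ random symbols. The generator matrix is $\big((1-\delta_0)^d+1/|\F|\big)$-unpredictable, so over large fields a constant $d$ achieves capacity. Random operations of this kind were studied in~\cite{RW15}.
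\end{itemize}

For Reed--Solomon and Hadamard codes, the bound $\eta=2^{-O(L/\eps)}$ of~\cite{AGL24} is better than ours. It has also been shown recently that all Reed--Solomon codes over prime fields are list-decodable to capacity with lists of polynomial size~\cite{BCPZZ26,Jer26}. Those proofs use derivatives of polynomials, and for bad evaluation sets the list size does grow with $n$~\cite{AGG26}.

\subsection{Average-radius list-recovery}

\begin{corollary}[List-recovery]\label{cor:lr}
In the setting of Corollary~\ref{cor:ld}, the following hold with probability at least $1-2^{-n}$.
\begin{enumerate}
\item[(a)] Every random codeword $X$ supported on at most $L$ codewords satisfies
\[ \frac1n\sum_{i=1}^nH(X_i)\ge(1-R-\eps)\,H(X). \]
\item[(b)] The code is $(\alpha,\ell,L)$-average-radius list-recoverable for all $\ell\ge1$ and $\alpha\in(R+\eps,1]$ such that
\[ L>(\ell/\alpha)^{\alpha/(\alpha-R-\eps)}. \]
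\end{enumerate}
\end{corollary}

Rudra and Wootters~\cite{RW18} obtained quasipolynomial lists for random linear codes at $99\%$ of capacity, and asked for polynomial ones. Brakensiek, Chen, Dhar and Zhang~\cite{BCDZ25} proved bounds of the form (b) for random linear and random Reed--Solomon codes over large enough fields. Corollary~\ref{cor:lr} extends this to every linear code of large enough distance. For instance, rate $0.99\alpha$ gives lists of size $(\ell/\alpha)^{O(1)}$. The form of the bound cannot be improved in general, since linear codes over large fields need lists of size $\ell^{\Omega(R/(\alpha-R))}$~\cite{LS25}. We note that \eqref{eq:adm} requires a field of size exponential in $\poly(L/\eps)$, which is larger than the fields allowed in~\cite{RW18}.

\subsection{Small alphabets and nonlinear codes}

Over a fixed field, the list size of random linear codes is now known very precisely~\cite{GHK11,GLS26,YZ26,Sil26}, and \cite{GM22} transfers such bounds to puncturings of linear codes. For nonlinear codes, the chaining bounds lose at least a constant factor in the rate. That loss can be removed.

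\begin{theorem}[Small alphabets]\label{thm:small}
Let $q\ge2$, $\eps\in(0,1)$, $r=\lceil6/\eps\rceil$ and $\rho\in(0,1-1/q)$. Let $\cD$ be any $q$-ary code of distance at least $1-1/q-q^{-2r}/8$. A random $n$-puncturing of rate $R\le1-H_q(\rho)-\eps$ is $(\rho,\lceil32q^{3r}/\eps\rceil)$-average-radius list-decodable with probability at least $1-q^{-n}$.
\end{theorem}

Combining this with Corollary~\ref{cor:ld} gives a statement in which nothing depends on the field.

\begin{corollary}[All fields]\label{cor:allq}
For each $\eps\in(0,1)$ there are $\eta=2^{-\poly(1/\eps)}$, $L=2^{\poly(1/\eps)}$ and $n_0=\poly(1/\eps)$ with the following property. Let $q$ be any prime power, $\rho\in(0,1-1/q)$ and $n\ge n_0$. Let $\cD$ be any linear code over $\F_q$ of distance at least $1-1/q-\eta$. A random $n$-puncturing of rate at most $1-H_q(\rho)-\eps$ is $(\rho,L)$-average-radius list-decodable with probability at least $1-2^{-n}$.
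\end{corollary}

Linearity cannot be dropped from Corollaries~\ref{cor:ld} and~\ref{cor:allq}.

\begin{proposition}\label{prop:nonlinear}
For every prime power $q$ and every $k\ge3$ there is a code over an alphabet of size $q+2$, with at most $q^k$ words and distance at least $1-1/q$, with the following property. For $n>2k$, with probability at least $1-q^{2k-n}$, a random $n$-puncturing has at least $q/2$ distinct codewords that each agree with one common word in at least $(1-2/q)(3k/2-3)$ coordinates.
\end{proposition}

Here the rate is at most $k/n$, so the list size grows with $q$ even at agreement close to $3R/2$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Profiles}

A \emph{profile} on $\F^t$ is a sequence $\boldsymbol\pi=(\pi_1,\dots,\pi_n)$ of linear maps defined on $\F^t$. Only their kernels matter, so we may treat them as $t\times t$ matrices. Given rows $g_1,\dots,g_n\in\F^k$ and a set $S\subseteq[n]$, define the solution space
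\[ K(S)=\{M\in\F^{t\times k}:\ \pi_iMg_i=0\text{ for all }i\in S\}. \]
For a subspace $K\subseteq\F^{t\times k}$ we write $Kg=\{Mg:M\in K\}$ and $\pi K=\{\pi M:M\in K\}$.

\begin{definition}
A family $(\pi_i)_{i\in T}$ is \emph{$\lambda$-expanding} if $\frac1{|T|}\sum_{i\in T}\dim(\pi_iU)\ge\lambda\dim U$ for every subspace $U\subseteq\F^t$.
\end{definition}

For $t\ge1$ this forces $\lambda\le1$. We need two facts: expansion passes to spaces of matrices, and it passes to random subfamilies.

\begin{lemma}\label{lem:tensor}
If $(\pi_i)_{i\in T}$ is $\lambda$-expanding, then $\frac1{|T|}\sum_{i\in T}\dim(\pi_iK)\ge\lambda\dim K$ for every subspace $K\subseteq\F^{t\times k}$.
\end{lemma}
\begin{proof}
Let $U_j\subseteq\F^t$ consist of the $j$-th columns of those $M\in K$ whose first $j-1$ columns vanish. Then $\dim K=\sum_j\dim U_j$. The corresponding space for $\pi_iK$ contains $\pi_iU_j$, so $\dim(\pi_iK)\ge\sum_j\dim(\pi_iU_j)$. Now average over $i$.
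\end{proof}

\begin{lemma}\label{lem:sample}
Let $\boldsymbol\pi$ be a $\lambda$-expanding profile on $\F^t$, let $\eps\in(0,1)$, and let $n\ge At^3/\eps^5$. Let $T\subseteq[n]$ be a uniformly random set of a fixed size at least $\eps n/10$. With probability at least $1-\eps^2/(16t)$, the family $(\pi_i)_{i\in T}$ is $(\lambda-\eps/4)$-expanding.
\end{lemma}
\begin{proof}
Fix $U\ne0$. The function $i\mapsto\dim(\pi_iU)/\dim U$ takes values in $[0,1]$ and has mean at least $\lambda$. By Hoeffding's inequality for sampling without replacement, its mean on $T$ is below $\lambda-\eps/4$ with probability at most $\exp(-\eps^3n/80)$.

It remains to count these functions. We use the theorem of R\'onyai, Babai and Ganapathy~\cite{RBG01}: over any field, $u$ polynomials of degree at most $d$ in $v$ variables have at most $\binom{ud+v}{v}$ zero-patterns. Write $U$ as the column span of a $t\times t$ matrix $Y$. The function is determined by which minors of $Y,\pi_1Y,\dots,\pi_nY$ vanish. These are at most $(n+1)4^t$ polynomials of degree at most $t$ in $t^2$ variables. So there are $\exp(O(t^3+t^2\log n))$ functions, and a union bound proves the lemma when $A$ is large.
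\end{proof}

\subsection{Subspace designs}

Subspaces $Z_1,\dots,Z_n$ of a finite-dimensional space $V$ form a \emph{$\tau$-design} if $\sum_i\dim(Z_i\cap Y)\le\tau n\dim Y$ for every subspace $Y\subseteq V$. The next lemma is essentially due to Chen and Zhang~\cite{CZ25}; we include the proof.

\begin{lemma}\label{lem:singleton}
Let $Z_1,\dots,Z_n$ be a $\tau$-design in $V$, and let $Q\subseteq V$ be nonempty. For each $i$, let $E_i\subseteq Q$ lie in a single coset of $Z_i$. Then $\sum_i(|E_i|-1)_+\le\tau n(|Q|-1)$.
\end{lemma}
\begin{proof}
We use induction on $|Q|$, the case $|Q|=1$ being trivial. Let the affine span of $Q$ have dimension $d\ge1$ and direction $Y$. Choose affinely independent points $x_0,\dots,x_d\in Q$. Let $Q_j$ be the set of points of $Q$ that lie in the affine span of $x_0,\dots,x_j$ but not in that of $x_0,\dots,x_{j-1}$. These $d+1$ nonempty sets partition $Q$, and points taken from different parts are affinely independent. So if $E_i$ meets $e$ parts, then $\dim(Z_i\cap Y)\ge e-1$. Hence
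\[ (|E_i|-1)_+\le\dim(Z_i\cap Y)+\sum_{j=0}^d(|E_i\cap Q_j|-1)_+. \]
Summing over $i$ and using induction on each $Q_j$ gives the bound $\tau nd+\tau n\sum_j(|Q_j|-1)=\tau n(|Q|-1)$.
\end{proof}

For list-recovery we use the discrete entropic Brascamp--Lieb inequality.

\begin{theorem}[{\cite[Theorem 1.8]{BCDZ25}}]\label{thm:bl}
Let $V$ be a finite-dimensional vector space over $\F$, let $p_1,\dots,p_n$ be linear maps defined on $V$, and let $s_1,\dots,s_n\ge0$. Suppose that $\dim Y\le\sum_is_i\dim p_i(Y)$ for every subspace $Y\subseteq V$. Then $H(X)\le\sum_is_iH(p_i(X))$ for every random variable $X$ with values in $V$.
\end{theorem}

\section{List-decoding of punctured codes over small alphabets}\label{sec:small}

As a warm-up we prove Theorem~\ref{thm:small}. We adapt the argument of Zyablov and Pinsker~\cite{ZP81}, which finds linearly independent codewords inside any large list. With no linear structure available, we look instead for codewords that are almost independent as random variables.

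\begin{proof}[Proof of Theorem~\ref{thm:small}]
Let $J$ be a uniformly random coordinate of $\cD$, and put $\theta=q^{-r}/2$. Call a sequence $c^1,\dots,c^j\in\cD$ \emph{spread} if, for all $i\le j$, $a\in[q]^{i-1}$ and $b\in[q]$,
\begin{equation}\label{eq:spread}
\PP\big[(c^1_J,\dots,c^{i-1}_J)=a,\ c^i_J=b\big]\le\tfrac1q\,\PP\big[(c^1_J,\dots,c^{i-1}_J)=a\big]+\theta.
\end{equation}
By induction, for a spread sequence of length $r$, each value of $(c^1_J,\dots,c^r_J)$ has probability at most $q^{-r}+2\theta=2q^{-r}$.

\begin{claim}\label{cl:spread}
Every set of at least $8q^{3r}$ words of $\cD$ contains a spread sequence of length $r$.
\end{claim}
\begin{proof}
Fix a spread sequence of length $i-1<r$, and fix $a$ and $b$. Let $T$ be the set of words that would violate \eqref{eq:spread} as the next term. Consider the random vectors in $\mathbb{R}^q$ given by
\[ \varphi_c=e_{c_J}-\tfrac1q(1,\dots,1)\qquad\text{and}\qquad\psi=\mathbf 1\big[(c^1_J,\dots,c^{i-1}_J)=a\big]\,e_b, \]
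with inner products averaged over $J$. All of them have norm at most $1$. The distance assumption gives $\ip{\varphi_c}{\varphi_{c'}}\le\theta^2/2$ for $c\ne c'$, and $\ip{\varphi_c}{\psi}>\theta$ for $c\in T$. If $T$ is nonempty, Cauchy--Schwarz gives
\[ \theta^2|T|^2<\Big\|\sum_{c\in T}\varphi_c\Big\|^2\le|T|+\theta^2|T|^2/2. \]
So $|T|<8q^{2r}$. There are at most $q^r$ pairs $(a,b)$, so the sequence can always be extended.
\end{proof}

Suppose that at least $32q^{3r}/\eps$ punctured words have average distance less than $\rho$ from $z$. By Markov's inequality, at least an $\eps/4$ fraction of them lie in the ball of radius $(1+\eps/2)\rho$ around $z$. By Claim~\ref{cl:spread}, this ball contains the puncturings of a spread sequence of length $r$. By concavity of $H_q$, the ball has at most $q^{(H_q(\rho)+\eps/2)n}$ points. A union bound over $z$ and over the sequence bounds the probability of this event by
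\[ q^n\cdot q^{Rnr}\cdot q^{(H_q(\rho)+\eps/2)nr}\cdot(2q^{-r})^n\le q^{2n-\eps rn/2}\le q^{-n}. \qedhere \]
\end{proof}

This argument needs a list size, and an accuracy in the distance, that depend on $q$. The next example shows that without linearity the list size must do so. It is modelled on Elkies's codes from rational functions~\cite{Elk01}.

\begin{proof}[Proof of Proposition~\ref{prop:nonlinear}]
The messages are the one-dimensional subspaces $\langle u\rangle$ of $\F_q^k$. There is one coordinate for each $2\times k$ matrix $Y$, and the symbol there is the subspace $\langle Yu\rangle$ of $\F_q^2$. It is either zero or one of $q+1$ lines. For distinct messages $\langle u\rangle$ and $\langle v\rangle$ and a random $Y$, the vectors $Yu$ and $Yv$ are independent and uniform. So the two symbols agree with probability at most $q^{-4}+1/(q+1)\le1/q$. This gives the distance, and it shows that the puncturing is injective with probability at least $1-q^{2k-n}$.

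Let $Y_1,\dots,Y_n$ be the chosen coordinates. Pick $u\ne0$ with $Y_iu=0$ for the first $\lfloor(k-1)/2\rfloor$ indices. For each of the next $k-2$ indices, the condition that $Y_iu$ and $Y_iv$ be dependent is one linear equation in $v$. So some $v\notin\langle u\rangle$ satisfies all of them. On these $s\ge3k/2-3$ coordinates, $Y_i$ has rank at most one on the plane spanned by $u$ and $v$. Thus at least $q$ of the $q+1$ messages in that plane receive the same symbol $z_i$. By Markov's inequality, at least half of these messages differ from $z$ on at most $2s/q$ of the $s$ coordinates.
\end{proof}

\section{Average-radius list-recovery of punctured linear codes}\label{sec:main}

Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $t\ge1$ and $\eps\in(0,1)$, and let $(n,\eta)$ be admissible for $(t,\eps)$. Let $G\in\F^{n\times k}$ be $\eta$-unpredictable, and let $\boldsymbol\pi$ be a fixed $(k/n+\eps)$-expanding profile on $\F^t$. Then
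\[ \PP\big[K([n])\ne0\big]\le\eta^{\eps^3n/(640t)}. \]
\end{theorem}

The expansion hypothesis is necessary up to $\eps$. If $\sum_i\dim(\pi_iU)<k\dim U$ for some $U$, then counting equations gives a nonzero solution with columns in $U$, for every $G$. We derive the consequences first and prove the theorem in Section~\ref{sec:proof}.

\subsection{Consequences of Theorem~\ref{thm:main}}\label{sec:cons}

Put $\tau=k/n+\eps$. For an arbitrary profile $\boldsymbol\pi$ on $\F^t$, fix a subspace $U_{\boldsymbol\pi}\subseteq\F^t$ that maximizes
\begin{equation}\label{eq:max}
\tau n\dim U-\sum_{i=1}^n\dim(\pi_iU).
\end{equation}
It does not depend on $G$.

\begin{corollary}\label{cor:profile}
Let $t,\eps,n,\eta$ and $G$ be as in Theorem~\ref{thm:main}, and let $\boldsymbol\pi$ be any fixed profile on $\F^t$. Except with probability $\eta^{\eps^3n/(640t)}$, every $M\in K([n])$ has all its columns in $U_{\boldsymbol\pi}$.
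\end{corollary}
\begin{proof}
Write $U_0=U_{\boldsymbol\pi}$ and assume $U_0\ne\F^t$. Each $\pi_i$ induces a map $\bar\pi_i:\F^t/U_0\to\pi_i(\F^t)/\pi_i(U_0)$. For $U\supseteq U_0$, maximality gives
\[ \sum_i\dim\bar\pi_i(U/U_0)=\sum_i\big(\dim\pi_iU-\dim\pi_iU_0\big)\ge\tau n\dim(U/U_0). \]
So the induced profile is $\tau$-expanding. Reducing the columns of a solution modulo $U_0$ gives a solution for the induced profile. By Theorem~\ref{thm:main}, that solution is zero except with the stated probability.
\end{proof}

\begin{remark}
Levi, Mosheiff and Shagrithaya~\cite{LMS25} show that maximizers of \eqref{eq:max} determine which profiles a random linear code over a large field contains. Corollary~\ref{cor:profile} therefore applies to other local properties in their framework, provided that these are described by $2^{O(n)}$ profiles and $\eta$ is small enough for the union bound.
\end{remark}

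We now show that every small set of codewords can be modelled inside a subspace design.

\begin{corollary}\label{cor:design}
Let $(n,\eta)$ be admissible for $(L,\eps)$, and let $G$ be $\eta$-unpredictable. With probability at least $1-2^{-n}$, the following holds for every nonempty $\Lambda\subseteq\F^k$ with $|\Lambda|\le L$. There are a space $V$, a $\tau$-design $Z_1,\dots,Z_n$ in $V$, and an injection $x:\Lambda\to V$ such that
\[ \ip{g_i}{u}=\ip{g_i}{v}\quad\Longrightarrow\quad x(u)-x(v)\in Z_i\qquad\text{for all }u,v\in\Lambda,\ i\in[n]. \]
\end{corollary}
\begin{proof}
Consider the profiles on $\F^L$ in which each $\ker\pi_i$ is the space of vectors that are constant on the classes of some partition of $[L]$. There are at most $L^{Ln}$ of them. By \eqref{eq:adm}, with $A\ge1280$, the failure probability in Corollary~\ref{cor:profile} is at most $(2L)^{-2Ln}$. So its conclusion holds for all these profiles with probability at least $1-2^{-n}$. Assume that it does.

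List the elements of $\Lambda$, with repetitions if necessary, as the rows $u_1,\dots,u_L$ of a matrix $M$. Let the $i$-th partition group the indices $a$ by the value of $\ip{g_i}{u_a}$. Then $M$ solves the corresponding profile, so its columns lie in $U_0=U_{\boldsymbol\pi}$.

Let $V$ be the dual space of $U_0$, and let $x_a\in V$ be the $a$-th coordinate functional restricted to $U_0$. If $u_a\ne u_b$, then $x_a$ and $x_b$ differ on some column of $M$. So choosing one index for each element of $\Lambda$ defines an injection $x$. Let $Z_i\subseteq V$ be the annihilator of $U_0\cap\ker\pi_i$. It contains $x_a-x_b$ whenever $a$ and $b$ lie in the same class of the $i$-th partition.

Finally, any subspace $Y\subseteq V$ is the annihilator of some $U\subseteq U_0$. Then $Z_i\cap Y$ is the annihilator of $(U_0\cap\ker\pi_i)+U$, so it has dimension $\dim\pi_iU_0-\dim\pi_iU$. By the maximality of $U_0$, these dimensions sum to at most $\tau n(\dim U_0-\dim U)=\tau n\dim Y$.
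\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ld}]
Assume the conclusion of Corollary~\ref{cor:design}. Let $\Lambda$ be a set of $L$ messages and let $z\in\F^n$. Apply Lemma~\ref{lem:singleton} with $Q=x(\Lambda)$ and $E_i=\{x(u):\ip{g_i}{u}=z_i\}$. The total agreement with $z$ is $\sum_i|E_i|\le n+\tau n(L-1)$. So the average distance from $z$ is at least $(1-1/L)(1-\tau)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lr}]
Assume again the conclusion of Corollary~\ref{cor:design}. Write $X=Gu$, where $u$ is a random message supported on a set $\Lambda$ of size at most $L$. Let $p_i:V\to V/Z_i$ be the quotient map. The design property says that $\sum_i\dim p_i(Y)\ge(1-\tau)n\dim Y$. Also $p_i(x(u))$ is a function of the symbol $X_i$. Theorem~\ref{thm:bl} now gives
\[ (1-\tau)n\,H(u)\le\sum_iH\big(p_i(x(u))\big)\le\sum_iH(X_i), \]
which proves (a).

For (b) we follow~\cite{BCDZ25}. Let $u$ be uniform on $L$ messages, let $\alpha_i=\PP[X_i\in S_i]$, and suppose that the average $\bar\alpha$ of the $\alpha_i$ exceeds $\alpha$. The at most $\ell$ values in $S_i$ contribute at most $\alpha_i\log(\ell/\alpha_i)$ to $H(X_i)$. Every other value that occurs has probability at least $1/L$, so these values contribute at most $(1-\alpha_i)\log L$. By the inequality above and concavity,
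\[ (1-\tau)\log L\le\bar\alpha\log(\ell/\bar\alpha)+(1-\bar\alpha)\log L. \]
Hence $\log L\le\frac{\bar\alpha}{\bar\alpha-\tau}\log(\ell/\bar\alpha)\le\frac{\alpha}{\alpha-\tau}\log(\ell/\alpha)$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:allq}]
Let $L_1=\lceil2/\eps\rceil$, and let $n_0$ and $\eta_1$ be the bounds in \eqref{eq:adm} for $(L_1,\eps/2)$. Put $\eta=(\eta_1/2)^{2r}/8$, where $r=\lceil6/\eps\rceil$. If $q<2/\eta_1$, apply Theorem~\ref{thm:small}. Otherwise $\cD$ has distance at least $1-\eta_1$, and Corollary~\ref{cor:ld} gives list size $L_1$ at radius at least $1-R-\eps\ge H_q(\rho)\ge\rho$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Fix the profile $\boldsymbol\pi$, and note that $k/n+\eps\le1$. Set
\[ \delta=\frac{\eps^2}{16t},\qquad w=\Big\lfloor\frac{\eps n}8\Big\rfloor,\qquad b=\Big\lceil\frac{10t}{\eps\delta}\Big\rceil,\qquad m=\Big\lceil\frac{2b}\delta\Big\rceil,\qquad\Gamma=m^b+1. \]
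Then $m=O(t^3/\eps^5)$ and $\log\Gamma=O(t^2\eps^{-3}\log(2t/\eps))$. So when $A$ is large, \eqref{eq:adm} implies
\begin{equation}\label{eq:params}
n\ge m,\qquad w\ge\eps n/10,\qquad2^w\ge2/\delta,\qquad\Gamma\eta\le2^{-4/\delta}\eta^{1/2}.
\end{equation}
Let $\cW=\{n-2w+1,\dots,n-w\}$ be a window of $w$ stopping times. The heart of the proof is a lemma in which $G$ is not random. It says that if a solution exists, then the rows of $G$ can be predicted.

\begin{lemma}\label{lem:predict}
There is a rule that takes a permutation $\sigma$ of $[n]$, a time $s\in\cW$ and vectors $g_{\sigma(1)},\dots,g_{\sigma(s)}$, and returns a union $B$ of at most $\Gamma$ hyperplanes in $\F^k$, with the following property. For every fixed matrix $G$ with $K([n])\ne0$,
\[ \PP_{\sigma,s}\big[g_{\sigma(s+1)}\in B\big]\ge\delta, \]
where $\sigma$ and $s\in\cW$ are independent and uniform.
\end{lemma}

Let us see why the lemma implies the theorem. Let $N(G,\sigma)$ be the number of $s\in\cW$ for which $g_{\sigma(s+1)}\in B$. If $K([n])\ne0$, then $\EE_\sigma N\ge\delta w$. Since $N\le w$, it follows that $\PP_\sigma[N\ge\delta w/2]\ge\delta/2$.

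Now fix $\sigma$, let $G$ be random, and reveal its rows in the order $\sigma$. At each time $s\in\cW$, the set $B$ is determined by the rows already seen. By unpredictability, the next row lies in $B$ with conditional probability at most $\Gamma\eta$. A union bound over subsets of $\cW$ gives $\PP_G[N\ge\delta w/2]\le2^w(\Gamma\eta)^{\delta w/2}$. Comparing the two estimates and using \eqref{eq:params},
\[ \PP\big[K([n])\ne0\big]\le\frac2\delta\cdot2^w(\Gamma\eta)^{\delta w/2}\le\frac2\delta\cdot2^{-w}\eta^{\delta w/4}\le\eta^{\eps^3n/(640t)}. \]
This proves Theorem~\ref{thm:main}, given Lemma~\ref{lem:predict}.

\subsection{Proof of Lemma~\ref{lem:predict}}

To lighten the notation we relabel the coordinates by $\sigma$, so that $(\pi_i,g_i)$ now means $(\pi_{\sigma(i)},g_{\sigma(i)})$. For a time $s\in\cW$, put
\[ \pi=\pi_{s+1},\qquad K=K([s]),\qquad K_i=K([s]\setminus\{i\}),\qquad K^+=\sum_{i\in[s]}K_i. \]
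Each $K_i$ contains $K$, and $\dim K_i-\dim K=\dim(\pi_iK_ig_i)\le t$. For $g\in\F^k$, define its set of \emph{pivotal} coordinates
\[ P(g)=\{i\in[s]:\ K_ig\ne Kg\}. \]
Call $g$ \emph{deficient} if
\[ |P(g)|\le b\qquad\text{and}\qquad k\dim(\pi Kg)<\dim(\pi K^+)-t\delta n. \]
All of these notions depend only on $\sigma$, $s$ and $g_1,\dots,g_s$.

\begin{claim}\label{cl:cover}
The deficient vectors lie in a union of at most $m^b$ hyperplanes.
\end{claim}
\begin{proof}
Split $[s]$ into $m$ parts, each of size at most $\lceil n/m\rceil\le2n/m$. For a deficient $g$, the set $P(g)$ is contained in a union $J$ of $b$ parts, not necessarily distinct. There are at most $m^b$ such unions, and each has $|J|\le2bn/m\le\delta n$. It is enough to show, for each $J$, that the deficient vectors $g$ with $P(g)\subseteq J$ do not span $\F^k$.

Suppose that they contain a basis $h_1,\dots,h_k$. Let $K^J=K+\sum_{i\in[s]\setminus J}K_i$. No $i\notin J$ is pivotal for $h_j$, so $K^Jh_j=Kh_j$. A matrix is determined by its products with $h_1,\dots,h_k$. Therefore
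\[ \dim(\pi K^J)\le\sum_{j=1}^k\dim(\pi K^Jh_j)=\sum_{j=1}^k\dim(\pi Kh_j)<\dim(\pi K^+)-t\delta n. \]
But $K^J$ has codimension at most $t|J|\le t\delta n$ in $K^+$, which is a contradiction.
\end{proof}

We can now state the rule. Let $B$ be the union of the hyperplanes from Claim~\ref{cl:cover}. If $\pi K\ne0$, add one more hyperplane, containing the proper subspace $\{g:\pi Kg=0\}$.

For the rest of the proof, fix $G$ with $K([n])\ne0$. All probabilities are over $\sigma$. The sequence of pairs $(\pi_i,g_i)$ is then exchangeable: its distribution is unchanged by permuting the positions. For $s\in\cW$, define
\[ a_s=\EE\dim(\pi Kg_{s+1}),\qquad h_s=\PP[g_{s+1}\in B],\qquad f_s=\PP\big[|P(g_{s+1})|>b\big]. \]
We must show that the average of $h_s$ over $\cW$ is at least $\delta$. The next two claims are the two properties of $K^+$ described in Section~\ref{sec:overview}.

\begin{claim}\label{cl:large}
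For every $s\in\cW$, we have $\EE\dim K^+\ge sa_s$.
\end{claim}
\begin{proof}
Consider the linear map $M\mapsto(\pi_iMg_i)_{i\in[s]}$. It sends $K_i$ onto a copy of $\pi_iK_ig_i$ that is supported in the $i$-th component alone. Hence $\dim K^+\ge\sum_{i\in[s]}\dim(\pi_iK_ig_i)$. Exchanging positions $i$ and $s+1$ gives
\[ \EE\dim(\pi_iK_ig_i)=\EE\dim(\pi K_ig_{s+1})\ge a_s, \]
where the inequality holds because $K_i\supseteq K$.
\end{proof}

\begin{claim}\label{cl:pivot}
The average of $f_s$ over $s\in\cW$ is at most $\delta$.
\end{claim}
\begin{proof}
For $0\le s<n$, let $\beta_s=\EE\dim\big(K([s])g_n\big)$. This sequence is nonincreasing and lies in $[0,t]$. By exchangeability, each $i\in[s]$ is pivotal for $g_{s+1}$ with probability
\[ \PP\big[K([s-1])g_n\ne K([s])g_n\big]\le\beta_{s-1}-\beta_s. \]
So $\EE|P(g_{s+1})|\le n(\beta_{s-1}-\beta_s)$. The sum over $s\in\cW$ telescopes, and the average is at most $nt/w\le10t/\eps\le\delta b$. Markov's inequality finishes the proof.
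\end{proof}

It remains to combine these claims with expansion. Fix $s\in\cW$ and put $\lambda=k/n+3\eps/4\le1$. Given the first $s$ positions, the spaces $K$ and $K^+$ are determined, and $\pi$ is a uniformly random member of the remaining family $(\pi_i)_{i>s}$. This family has at least $w\ge\eps n/10$ members. By Lemma~\ref{lem:sample}, it is $\lambda$-expanding with probability at least $1-\delta$. We use this twice.

First, $K\supseteq K([n])\ne0$, so some matrix in $K$ has a nonzero column $u$. Applying expansion to the line spanned by $u$ shows that $\pi K\ne0$ with probability at least $\lambda-\delta$. If $\pi K\ne0$ and $g_{s+1}\notin B$, then $\dim(\pi Kg_{s+1})\ge1$. So
\begin{equation}\label{eq:alower}
a_s\ge3\eps/4-\delta-h_s.
\end{equation}
Second, Lemma~\ref{lem:tensor}, Claim~\ref{cl:large} and the trivial bound $\dim K^+\le tk$ give
\begin{equation}\label{eq:lower}
\EE\dim(\pi K^+)\ge\lambda\,\EE\dim K^+-\delta tk\ge\lambda sa_s-\delta tk.
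\end{equation}

For an upper bound, suppose that $g_{s+1}\notin B$ and $|P(g_{s+1})|\le b$. Then $g_{s+1}$ is not deficient, so $\dim(\pi K^+)\le k\dim(\pi Kg_{s+1})+t\delta n$. In every other case $\dim(\pi K^+)\le tk$. Therefore
\begin{equation}\label{eq:upper}
\EE\dim(\pi K^+)\le ka_s+t\delta n+tk(h_s+f_s).
\end{equation}

Since $s\ge(1-\eps/4)n$ and $\lambda\le1$, we have $\lambda s-k\ge\eps n/2$. Comparing \eqref{eq:lower} with \eqref{eq:upper} and using $k\le n$, we get
\[ \tfrac\eps2\,a_s\le t(2\delta+h_s+f_s). \]
Substituting \eqref{eq:alower} gives
\[ 6t\delta=\tfrac38\eps^2\le t(2\delta+h_s+f_s)+\tfrac\eps2(\delta+h_s)\le t(3\delta+2h_s+f_s). \]
Finally, we average over $s\in\cW$ and apply Claim~\ref{cl:pivot}. The average $\bar h$ of the $h_s$ satisfies $6\delta\le4\delta+2\bar h$, so $\bar h\ge\delta$. This proves Lemma~\ref{lem:predict}, and with it Theorem~\ref{thm:main}. \qed

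\section{Conclusion}

We have answered Question~\ref{q:main} for linear codes over large fields. Once the distance exceeds a constant that depends only on the list size and the gap to capacity, random puncturings approach the generalized Singleton bound and match the list-recovery bounds of~\cite{BCDZ25}. Capacity itself is achieved over every field. Over small alphabets linearity is not needed for this, and over large ones it is.

Some questions remain. The first is the right value of $\eta$. We need $2^{-\poly(L/\eps)}$, and we do not know whether the dependence on $L$ is necessary for general codes. The second concerns codes whose symbols are long vectors over a small field. There the number of pivotal coordinates can grow with the length of a symbol, and our argument does not apply. The third is whether the list size in Theorem~\ref{thm:small} can be reduced to $O(1/\eps)$ for nonlinear binary codes.

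\end{document}
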